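\documentclass[journal]{IEEEtran}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\score}{\mathsf{sc}}
\newcommand{\dep}{\mathsf{dep}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title{The Exact Noise Threshold of\\ Multiparty Interactive Coding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In multiparty interactive coding, $n$ parties run a distributed protocol over a network whose links are corrupted by an adversary. The largest tolerable fraction of errors is known to be of order $1/n$. Its value has been known only for two parties, where Braverman and Rao showed that it is $1/4$.

We determine this threshold for every network $G$. For coding schemes with a fixed order of speaking over a large alphabet, it is exactly $1/(2h(G))$, where $h(G)$ is the value of a linear program. On undirected networks this program is the Held--Karp relaxation of the traveling salesman problem. The threshold is thus $1/(2n)$ on Hamiltonian networks and $1/(4(n-1))$ on trees.

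We give two schemes that come arbitrarily close to the threshold. The first is deterministic, and has positive rate on every network and constant rate on trees. The second is computationally efficient. On every network it has constant rate when the messages of the protocol have polylogarithmic length, and polylogarithmic overhead otherwise. Both schemes withstand insertions, deletions and substitutions by a non-oblivious adversary, and neither uses shared randomness.
\end{abstract}

\section{Introduction}
\IEEEPARstart{N}{oise} is harder to correct in a conversation than in a single message, because each reply depends on what was heard before it. Schulman~\cite{S92,S96} showed that any two-party protocol can nevertheless be protected against a small constant fraction of adversarial errors, at a constant cost in communication. Braverman and Rao~\cite{BR14} then found the largest such fraction. If the order of speaking is fixed and the alphabet is a large constant, every fraction below $1/4$ can be tolerated, and $1/4$ cannot.

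Rajagopalan and Schulman~\cite{RS94} brought interactive coding to networks of $n$ parties with random noise. Against an adversary, no network can tolerate more than an $O(1/n)$ fraction of errors, since that suffices to silence the party that speaks least. Jain, Kalai and Lewko~\cite{JKL15} reached $\Omega(1/n)$ on the star. Hoza and Schulman~\cite{HS16} reached it on every network, with a logarithmic factor in communication. Gelles, Kalai and Ramnarayan~\cite{GKR1,GKR2} gave computationally efficient schemes of constant rate, which also handle insertions and deletions. On a network with $m$ links, their schemes tolerate a fraction $\Omega(1/m)$ of oblivious noise and $\Omega(1/(m\log m))$ of non-oblivious noise.

These results fix the order of magnitude of the tolerable noise. They do not say how much noise a given network can bear, or which property of the network decides it. To our knowledge, the answer was not known for any network with more than two parties.

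\subsection{Our Contributions}
We answer both questions for every network. View the network as a strongly connected directed graph $G=(V,E)$, in which an undirected edge is a pair of opposite links. Define $h(G)$ as the optimum of
\begin{equation}\label{eq:lp}
\min\sum_{e\in E}x_e\quad\text{subject to}\quad x\ge0,\quad \sum_{e\text{ leaves }U}x_e\ge1,
\end{equation}
with one constraint for each nonempty $U\subsetneq V$.

\begin{theorem}[The threshold, informal]\label{thm:main}
Let $G$ be any network and let $\delta>0$.
\begin{enumerate}
\item Every protocol over $G$ has a deterministic coding scheme, with a fixed order of speaking, that tolerates a fraction
\[
\frac{1-\delta}{2h(G)}
\]
of insertions, deletions and substitutions. The alphabet depends only on $\delta$. The communication grows by a factor $O_\delta(n)$, however long the protocol is, and by a factor $O_\delta(1)$ if $G$ is a tree.
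\item Up to rounding, no scheme with a fixed order of speaking tolerates a fraction $1/(2h(G))$, whatever its rate, alphabet or running time.
\end{enumerate}
\end{theorem}

For an undirected network, adding the variables of opposite links turns~\eqref{eq:lp} into the program that minimizes the total edge weight subject to every cut having weight at least $2$. This is the Held--Karp bound~\cite{HK70} for the traveling salesman problem in the shortest-path metric of $G$~\cite{GB93}. In particular, the threshold can be computed in polynomial time. Table~\ref{table:examples} lists some values.

\begin{table}[t]
\caption{The threshold of some undirected networks.}
\label{table:examples}
\centering
\begin{tabular}{lcc}
\hline\hline
\textbf{Network} & $h(G)$ & \textbf{Threshold}\\
\hline
One edge~\cite{BR14} & $2$ & $1/4$\\
Any tree & $2(n-1)$ & $1/(4(n-1))$\\
$K_{2,n-2}$, $n\ge4$ & $2(n-2)$ & $1/(4(n-2))$\\
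Any Hamiltonian graph & $n$ & $1/(2n)$\\
$d$-regular and $d$-edge-connected & $n$ & $1/(2n)$\\
\hline\hline
\end{tabular}
\end{table}

Our second result reaches the same threshold efficiently, at a rate that does not decay polynomially with $n$.

\begin{theorem}[Efficient coding at the threshold, informal]\label{thm:main2}
Let $G$ have $m$ links, and let $\Pi$ be a protocol of $T\ge n$ rounds with $b$-bit messages. There is a polynomial-time coding scheme for $\Pi$, with a fixed order of speaking and private coins, that tolerates a fraction $(1-\delta)/(2h(G))$ of errors and communicates
\[
O_\delta\big(T\,(mb+m\log T+n\log^2T)\big)
\]
bits, in symbols of $O_\delta(\log(bT))$ bits.
\end{theorem}

The protocol $\Pi$ itself communicates $Tmb$ bits. So the rate is constant on every network once $b\ge\log^2T$, and the overhead is $O_\delta(\log^2T)$ even for $b=1$.

Three limits of these results should be noted. First, the threshold is for a fixed order of speaking, as in~\cite{BR14,HS16}. Adaptive orders can do better by a constant factor already for two parties~\cite{GHS14}. Second, we do not determine the threshold for the binary alphabet. Third, we measure the rate against a protocol that uses every link in every round. Protocols with any other order of speaking are covered by treating silence as a message, but for them we do not match the rate of~\cite{GKR1}.

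\subsection{Organization}
The rest of this section explains the main ideas and reviews earlier work. Section~\ref{sec:prelim} defines the model. Section~\ref{sec:converse} proves the impossibility result, and Section~\ref{sec:det} gives the deterministic scheme. The efficient scheme is described in Section~\ref{sec:eff} and analyzed in Section~\ref{sec:analysis}.

\subsection{Coding Scheme: Key Ideas}
Among $N$ scheduled transmissions, some directed cut carries at most $N/h(G)$, and corrupting half of them confuses the far side. To match this attack, we send almost all communication in \emph{sweeps}. A sweep uses each link in proportion to an optimal solution of~\eqref{eq:lp}, so that $B$ symbols cross every cut out of about $Bh(G)$ in total. We must then survive an average of almost $B/2$ errors per sweep. No constant factor may be lost, and the standard techniques lose several.

The first loss comes from tree codes. An adversary that corrupts just over half of the last $j$ symbols makes the nearest codeword wrong in its last $j$ steps. The receiver then moves $j$ steps in a wrong direction, although the evidence for that direction was almost nil. We replace nearest-codeword decoding by a decoder that hedges. Each possible history of the sender asks that the receiver's estimate lie in a certain ball in the tree of transcripts. The distance of the code implies that any two of these balls meet. Balls in a tree have the Helly property, so a single estimate satisfies all histories at once.

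The second loss comes from routing. We collect information at a leader and send it back out. If the two directions took turns, the adversary would attack only one of them. So each symbol serves both directions, and both are pipelined. This proves Theorem~\ref{thm:main}. The pipeline has latency up to $n$ sweeps, which costs a factor $n$ in the rate.

To remove that factor we let the two directions take turns after all, but ask less of them. An outward sweep and an inward sweep, each ordered along its own trees, form a \emph{poll} with no latency. A poll gives the leader only a short list of possible answers. Removing the true answer from the list costs the adversary almost $B$ errors per two sweeps, which is exactly the threshold rate. So unless it spends at that rate, the leader makes progress on a list of candidate transcripts. The leader recovers from long interruptions by probing old candidates at random, at every time scale.

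It remains to choose from the list. This is a short protocol, so it can afford the slow pipeline, which rides on the same symbols. The parties repeat it, and each takes a vote weighted by its confidence. Errors spent on stalling the list are charged against the same budget as errors spent on swaying the vote.

\subsection{Related work}
For two parties, Ghaffari, Haeupler and Sudan~\cite{GHS14} and Ghaffari and Haeupler~\cite{GH14} reached $1/4$ efficiently. They did so by combining list decoding with a vote weighted by confidence, and we borrow that plan in Section~\ref{sec:eff}. List decoding for two parties was also developed by Braverman and Efremenko~\cite{BE17}. Those list decoders are built for two parties, and ours is different. Over the binary alphabet, Gupta and Zhang~\cite{GZ22} showed that the two-party threshold is $1/6$. See~\cite{G17} for a survey.

In networks, Hoza and Schulman~\cite{HS16} determined the threshold up to a constant factor, for directed graphs as well. Censor-Hillel, Gelles and Haeupler~\cite{CGH19} reached $\Omega(1/n)$ in asynchronous networks of unknown topology, with overhead $O(n\log^2n)$. Fischer and Parter~\cite{FP23} corrected a round of messages by summing sparse-recovery sketches over a packing of trees, as our polls do. For one-way multicast, it is classical that half of the minimum cut can be corrected~\cite{YC06}.

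Our potential function is a continuous form of the one in~\cite{S96,RS94}, and our use of confidence goes back to Forney~\cite{F66}. Explicit good tree codes were recently constructed~\cite{DO26,W26}. The efficient decoder of~\cite{W26} corrects a small constant fraction of errors, which is not enough here. Our efficient scheme uses no tree codes.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notations}
Logarithms are to base $2$. We assume that $1/\delta$ is an integer and that $\delta\le1/10$. The notation $O_\delta$ hides factors that depend only on $\delta$.

\paragraph{Networks and protocols}
The network $G=(V,E)$ is a strongly connected directed graph, known to all, with $n\ge2$ parties and $m$ links. We write $h=h(G)$. Every party needs outgoing weight $1$ in~\eqref{eq:lp}, so $h\ge n$. The union of an inward and an outward spanning tree is feasible, so $h\le2(n-1)$.

In each of the $T$ rounds of a protocol $\Pi$, every link carries a $b$-bit message. The message is a function of the sender's input and of the messages it received in earlier rounds. This function is defined on all histories, and any coins of $\Pi$ are part of the inputs. A party's \emph{view} is the sequence of messages it receives. We extend $\Pi$ beyond round $T$ by zero messages, and call its noiseless execution the \emph{true} one.

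\paragraph{Coding schemes and noise}
A coding scheme has a \emph{schedule}, which is a sequence of $N$ links fixed in advance. In each time slot, the scheduled link carries one symbol. Parties may toss private coins. The scheme succeeds if every party outputs its true view.

The adversary is computationally unbounded. It knows the inputs and all coins tossed so far. It may substitute, delete or insert symbols, and each such act is one error. Receivers ignore unscheduled symbols and replace missing ones by a default, so it suffices to treat substitutions. A scheme \emph{tolerates a fraction $\mu$} if it succeeds against every adversary that makes at most $\mu N$ errors.

\paragraph{Codes}
We use the following standard facts.
\begin{enumerate}
\item[(C1)] Over a field with at least $\ell$ elements, the Reed--Solomon code of length $\ell$ and dimension $k$ is linear, has distance $\ell-k+1$, and is efficiently decodable below half its distance. If $k\le\delta^2\ell/4$, at most $2/\delta$ codewords agree with a given word in $\delta\ell$ or more coordinates, and they can be found efficiently~\cite{GS99}.
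\item[(C2)] Over such a field, there is a linear map $\F^\ell\to\F^{2\lambda}$, the \emph{syndrome}, from which any vector with at most $\lambda$ nonzero entries can be recovered efficiently.
\item[(C3)] Over a field of size $O_\delta(1)$, there are linear codes of every large length $\ell$, with distance at least $(1-\delta)\ell$ and dimension $\Omega(\delta\ell)$. This is the Gilbert--Varshamov bound.
\item[(C4)] For each $d\ge2$ there is a \emph{tree code} with $d^{O(1/\delta)}$ output symbols~\cite{S96}. It encodes a sequence over $d$ letters one letter at a time, each output symbol depending only on the prefix read so far. If two sequences of length $s$ have a longest common prefix of length $j$, their encodings agree in at most $\delta(s-j)$ of the last $s-j$ positions.
\end{enumerate}

\paragraph{Sweeps}
Fix an optimal solution $x$ of~\eqref{eq:lp}, a party called the \emph{leader}, and an integer $B\ge m/(\delta n)$. Make $\lceil Bx_e\rceil$ \emph{copies} of each link $e$. There are at most
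\begin{equation}\label{eq:sweep}
Bh+m\le(1+\delta)Bh
\end{equation}
copies, and at least $B$ of them leave every nonempty $U\subsetneq V$.

Edmonds' theorem~\cite{E73} states that if at least $B$ arcs of a multigraph leave every proper vertex set containing a given root, then there are $B$ arc-disjoint spanning trees directed away from that root. They can be found in polynomial time~\cite{Ga95}. Applying it to the copies and to their reversals, we obtain $B$ disjoint \emph{out-trees} directed away from the leader, and $B$ disjoint \emph{in-trees} directed toward it. A copy may lie in one tree of each kind. A \emph{sweep} sends one symbol over each copy.

\section{An upper bound on the tolerable noise}\label{sec:converse}

\begin{theorem}\label{thm:converse}
Let $\Pi$ be any protocol whose first round has each party send a private input bit on all its outgoing links. For every coding scheme for $\Pi$ with $N$ slots, there are inputs and an adversary making at most $\lceil N/(2h)\rceil$ errors for which the scheme fails with probability at least $1/2$.
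\end{theorem}
\begin{proof}
Let $N_e$ be the number of slots on link $e$. Choose a nonempty $U\subsetneq V$ that minimizes the number $c$ of slots leaving it. If $c>0$, then $(N_e/c)_{e\in E}$ is feasible for~\eqref{eq:lp}. Hence $c\le N/h$ in all cases.

Choose a link $(u,v)$ leaving $U$, and fix all inputs except the bit of $u$. Consider an experiment with two independent copies $U_0,U_1$ of the parties in $U$, where $u$ has bit $i$ in $U_i$. Both copies receive everything that $V\setminus U$ sends into $U$. The parties outside $U$ receive the first $\lceil c/2\rceil$ symbols that leave $U$ from $U_0$, and the rest from $U_1$.

For either value of $i$, this experiment is an execution in which $U_i$ is real and the adversary simulates $U_{1-i}$, making at most $\lceil c/2\rceil$ errors. The output of $v$ has the same distribution in the two cases, but must reveal $i$. So it is wrong with probability at least $1/2$ in one of them.
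\end{proof}

\section{A deterministic coding scheme}\label{sec:det}
In this section we prove the following theorem. With Theorem~\ref{thm:converse}, it gives Theorem~\ref{thm:main} after rescaling $\delta$. We take $b=1$, since longer messages can be sent bit by bit.

\begin{theorem}\label{thm:det}
Every $T$-round protocol over $G$ with $b=1$ has a deterministic coding scheme that tolerates a fraction $(1-6\delta)/(2h)$. Its alphabet has size $O_\delta(1)$, and it has $N=O_\delta(nmT)$ slots. If $G$ is an undirected tree, then $N=O_\delta(mT)$ suffices.
\end{theorem}

We first turn sweeps into links that report their own confidence. We then show how to run any protocol over such links with no loss.

\subsection{Soft links}
\begin{definition}
A \emph{soft link} gives its receiver a guess $\hat\sigma$ of the message sent, and a confidence $\gamma\in[0,1]$. The \emph{score} of a message $\sigma$ is $\score(\sigma)=\gamma$ if $\sigma=\hat\sigma$, and $\score(\sigma)=-\gamma$ otherwise. The \emph{reliability} of the transmission is the score of the message that was really sent.
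\end{definition}
Scores are at most $1$, and the scores of two distinct messages sum to at most $0$.

We build soft links for a virtual \emph{star}. Its hub is played by the leader. It has one leaf for each party, including the leader, and a link in each direction between the hub and each leaf. A \emph{frame} is a block of $F\ge n/\delta$ consecutive sweeps.

\begin{lemma}\label{lem:frame}
Take a linear code over $\F$ with length $B(F-n)$ and distance $d\ge(1-\delta)B(F-n)$. Suppose that each link of the star has a message to send, and that the messages in each direction together fit in the dimension of the code. Then all of them can be sent in one frame, using two elements of $\F$ in each symbol. If the frame has $f$ errors, every link has reliability at least
\[
1-2\delta-\frac{2f}{BF}.
\]
The order of transmissions within a sweep is arbitrary.
\end{lemma}
\begin{proof}
Index the coordinates of the code by pairs $(j,s)$, with $1\le j\le B$ and $1\le s\le F-n$.

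The hub encodes the concatenation of its messages. Coordinate $(j,s)$ is forwarded down out-tree $j$ in the first element of each symbol. It enters a party of depth $i$ in sweep $s+i$.

Each leaf encodes the vector that holds its own message in its own block and is zero elsewhere. Coordinate $(j,s)$ of these codewords is summed up in-tree $j$ in the second element of each symbol. The partial sum leaves a party of depth $i$ in sweep $s+n-i$. By linearity, the total is the encoding of the concatenated messages.

Each transmitted symbol carries at most one coordinate in each direction. So each receiver gets a word at distance at most $f$ from the right codeword. If some codeword is at distance $D<d/2$ from it, the receiver takes its guess from that codeword and sets $\gamma=(d-2D)/(BF)$. Otherwise it sets $\gamma=0$.

If the codeword is right, then $D\le f$. If it is wrong, then $D\ge d-f$, so $\gamma\le(2f-d)/(BF)$. If there is none, then $f\ge d/2$. In each case the reliability is at least $(d-2f)/(BF)$. Finally, $d/(BF)\ge(1-\delta)^2\ge1-2\delta$.
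\end{proof}

\subsection{The potential function}\label{sec:potential}
Fix a protocol over a network in which every party has an incoming link, and a bound $S$ on the number of steps of its simulation. For each link, form the rooted tree of all sequences of at most $S+1$ messages. Give each edge length $1$, and allow points in the interior of edges. A point at depth $\ell$ specifies $\lceil\ell\rceil$ messages. For a leaf $y$ of this tree, define
\[
P_y(z)=S+1-\dist(z,y).
\]
If $z$ has depth $\ell$ and leaves the path to $y$ at depth $c$, then $P_y(z)=2c-\ell$. In particular $P_y(z)\le\ell$. We write $P$ for $P_y$ when $y$ is the true sequence of the link. If $P(z)\ge T$, the first $T$ messages of $z$ are true.

The receiver of each link holds an \emph{estimate}, which is a point in that link's tree. Initially it is the root. Suppose that the estimates held by a party have minimum depth $\ell\le S$. The party runs the protocol on their first $\lceil\ell\rceil$ messages, and so obtains $\lceil\ell\rceil+1$ messages for each outgoing link. The point at depth $\ell+1$ on this sequence is the \emph{target} of that link.

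To \emph{move by $\gamma$ toward $\tau$} is to travel distance $\gamma$ along the path to $\tau$, stopping early if $\tau$ is reached.

\begin{lemma}\label{lem:potential}
\leavevmode
\begin{enumerate}
\item If $z'$ is obtained by moving from $z$ by $\gamma$ toward $\tau$, then $P(z')\ge\min\{P(z)+\gamma,P(\tau)\}$. Also $P(z')\ge P(z)-\gamma$.
\item If all estimates held by a party have $P\ge\theta$, then all its targets have $P\ge\theta+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Along a path in a tree, the distance to a fixed point first falls at unit rate and then rises at unit rate. This gives the first part.

For the second, let $\ell$ be the minimum depth of the estimates, so that $\theta\le\ell$. If the first $\lceil\ell\rceil$ messages of every estimate are true, each target lies on its true path and has $P=\ell+1$. Otherwise, let $c<\ell$ be the largest integer such that the first $c$ messages of every estimate are true. Some estimate leaves its true path at depth $c$, so $\theta\le2c-\ell$. The first $c+1$ messages of each target are true, so it has $P\ge2(c+1)-(\ell+1)\ge\theta+1$.
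\end{proof}

\subsection{Decoding without loss}
\begin{lemma}\label{lem:helly}
Consider a protocol in which each link $e$ has a finite message alphabet $\Gamma_e$ with $|\Gamma_e|\ge2$. It has a deterministic simulation of $S$ steps over soft links, which sends $O_\delta(\log|\Gamma_e|)$ bits on $e$ in each step and has the following property. If every link has reliability at least $g_i$ in step $i$, then all final estimates satisfy
\[
P\ge\sum_{i=1}^S(g_i-\delta).
\]
\end{lemma}
\begin{proof}
\emph{The sender.} Call a point a \emph{grid point} if its depth is a multiple of $\delta$. The sender of a link holds a grid point $z$, initially the root. In each step it computes the target from its current estimates, and rounds it toward the root to a grid point. It then moves $z$ by $1$ toward that point.

Only $O(|\Gamma_e|/\delta)$ grid points lie within distance $1$ of a given one, so a move is a letter from an alphabet of that size. Unused letters mean that $z$ stays in place. The sender transmits its moves with the tree code of (C4).

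\emph{The receiver.} Consider the end of step $s$. For a sequence $\omega$ of $s$ moves, let $z_\omega(j)$ be the point reached after $j$ of them. Let $\score_i(\omega)$ be the score, in step $i$, of the $i$th symbol of the encoding of $\omega$. Put
\[
A_j(\omega)=\sum_{i=j+1}^{s}\big(\score_i(\omega)-\delta\big).
\]
For each $\omega$ and each leaf $y$, let $\mathcal B(\omega,y)$ be the set of points $z$ of depth at most $s$ such that
\begin{equation}\label{eq:ball}
P_y(z)\ge\min_{0\le j\le s}\big\{P_y(z_\omega(j))+A_j(\omega)\big\}.
\end{equation}
This set is an intersection of two balls, so it is a closed subtree. The receiver takes as its estimate any point that lies in all these sets.

We show that such a point exists. A finite family of pairwise intersecting subtrees of a tree has a common point, so it suffices to consider two sets $\mathcal B(\omega,y)$ and $\mathcal B(\omega',y')$. Let $j$ be the length of the longest common prefix of $\omega$ and $\omega'$. Write $z_0=z_\omega(j)=z_{\omega'}(j)$, $A=A_j(\omega)$ and $A'=A_j(\omega')$.

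After position $j$, the two encodings agree in at most $\delta(s-j)$ positions. The two scores sum to at most $2$ at each of these positions, and to at most $0$ at the others. Hence
\[
A+A'\le0.
\]
Assume by symmetry that $A\ge A'$. If $A\le0$, then $z_0$ lies in both sets. Otherwise, move from $z_0$ by $A$ toward $y$. As $A\le s-j$, the new point has depth at most $s$. Its value of $P_y$ is $P_y(z_0)+A$. Its value of $P_{y'}$ is at least $P_{y'}(z_0)-A\ge P_{y'}(z_0)+A'$. So it lies in both sets.

\emph{Progress.} Let $\Phi_s=\sum_{i\le s}(g_i-\delta)$. We prove by induction that, after step $s$, every sender's point and every estimate has $P\ge\Phi_s$. This holds for $s=0$.

In step $s$, each target has $P\ge\Phi_{s-1}+1$ by Lemma~\ref{lem:potential}, and rounding costs at most $\delta$. By the same lemma, the sender's new point has $P\ge\Phi_{s-1}+1-\delta\ge\Phi_s$. Now apply~\eqref{eq:ball} to the moves really made and the true leaf. Each term of the minimum is at least $\Phi_j+\sum_{i=j+1}^s(g_i-\delta)=\Phi_s$. So the estimate has $P\ge\Phi_s$ too.
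\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:det}}
Rewrite $\Pi$ as a $2T$-round protocol on the star. In odd rounds, each leaf sends the hub its outgoing bits. In even rounds, the hub sends each leaf its incoming bits. Apply Lemma~\ref{lem:helly} with $S=T/\delta$. In each step, the links of the star carry $O_\delta(m)$ bits in total.

Take $B=\lceil m/(\delta n)\rceil$. By (C3) and Lemma~\ref{lem:frame}, one step fits in a frame of $F=O_\delta(n)$ sweeps, over an alphabet of size $O_\delta(1)$. By~\eqref{eq:sweep},
\[
N\le(1+\delta)BhFS=O_\delta(nmT).
\]
The adversary makes at most $(1-6\delta)N/(2h)\le(1-5\delta)BFS/2$ errors. By Lemmas~\ref{lem:frame} and~\ref{lem:helly}, every final estimate has
\[
P\ge(1-3\delta)S-(1-5\delta)S=2T.
\]
So every party learns its true view.

If $G$ is an undirected tree, then $h=m$. Apply Lemma~\ref{lem:helly} to $\Pi$ on $G$ itself, with $S=T/\delta$ and $N=mS$. Treat each link as a soft link with confidence $1$. Set $g_i=-1$ if step $i$ has an error, and $g_i=1$ otherwise. There are at most $(1-6\delta)S/2$ errors, so every final estimate has $P\ge5\delta S\ge T$. \hfill$\blacksquare$

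\section{An efficient coding scheme}\label{sec:eff}

\subsection{Overview}
The scheme consists of $1/\delta$ \emph{epochs}, each of $S$ \emph{steps}. A step has three phases: an \emph{out-sweep}, a \emph{direct exchange} on all links of $G$, and an \emph{in-sweep}. In an out-sweep, the copies of each out-tree are scheduled from the leader outward. In an in-sweep, the copies of each in-tree are scheduled from the leaves inward. Copies outside these trees are scheduled arbitrarily.

A symbol consists of three field elements, and two procedures run at the same time. The \emph{search} uses the first element. It starts afresh in each epoch and produces candidate transcripts. The \emph{selection} uses the other two elements of the symbols in the sweeps. It looks for a correct transcript among the candidates of earlier epochs. Only the leader tosses coins.

\subsection{Parameters}
By padding $\Pi$, we assume that $T\ge C_0n$ for a large $C_0=C_0(\delta)$. Let $\F$ be a field of characteristic $2$ whose size is a large enough polynomial in $bT$. A message of $\Pi$ is a vector of $\kappa=\lceil b/\log|\F|\rceil$ field elements. Set
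\begin{gather*}
S=4T/\delta,\qquad L=2/\delta,\qquad M=8/\delta,\\
R=\lceil LM\ln(8/\delta)\rceil,\qquad B=\lceil C(m\kappa/n+\log T)\rceil,\\
\lambda=\lfloor4B/r\rfloor.
\end{gather*}
Here $r$ is a large even constant depending on $\delta$, and $C$ is a constant that is large compared with $r$.

The queries and responses below are padded to a common length of
\[
K=O\big(LM(\lambda+1)+R\log S\big)
\]
field elements. By the choice of $r$ and $C$, we have
\begin{equation}\label{eq:params}
LK\le\delta^2B/4\qquad\text{and}\qquad m+mr\kappa\le\delta Bn.
\end{equation}
Let $\Enc$ be the Reed--Solomon code of length $B$ and dimension $LK$. To \emph{list decode} is to find all codewords that agree with a word in at least $\delta B$ coordinates. By (C1) there are at most $L$ of them. Syndromes are those of (C2), for vectors in $\F^{m\kappa}$ with at most $\lambda$ nonzero entries.

\subsection{Records, proposals and tests}
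Steps are numbered consecutively across epochs. In step $s$ the leader issues a query $a_s$, and each party obtains a list of possible queries. A party serves every query in its list, since it cannot tell which one is real.

A \emph{record} is a tentative view of a party for some number of rounds. Together with the party's input, it determines the messages that the party sends. Records are filed under triples $(s,a,i)$, consisting of a step, a query in the party's list for that step, and an index. A party \emph{holds} $(s,i)$ if it has a record filed under $(s,a_s,i)$.

A \emph{proposal} is the leader's description of a candidate transcript. It is either the empty proposal, of depth $0$, or a triple $p=(s,i,e)$. Here $e\in\F^{m\kappa}$ has at most $\lambda$ nonzero entries, and is a correction for the last round of the records $(s,i)$. To \emph{apply} $e$, a party adds the entries for its incoming links to the last round of its record. The depth $\dep(p)$ is one more than the depth of the proposal that has index $i$ in the query $a_s$.

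\begin{definition}
The proposal $p=(s,i,e)$ is \emph{valid} if every party holds $(s,i)$, and applying $e$ gives each party its true view of the first $\dep(p)$ rounds. The empty proposal is valid.
\end{definition}

The leader refers to proposals and tests them with a fresh uniform \emph{seed} $\rho\in\F$. The \emph{fingerprint} of a query $a\in\F^K$ is $\sum_ja_{(j)}\rho^j$, where $a_{(j)}$ is its $j$th entry. A \emph{reference} to $(s,i,e)$ consists of $s$, $i$ and the fingerprint of $a_s$. To look it up, a party finds the unique query $a$ in its list for step $s$ that has this fingerprint, and retrieves the record $(s,a,i)$. If it cannot do so, the look-up fails.

Number the parties $1,\dots,n$. Number the triples (round, link, position within a message) by consecutive integers greater than $n$. The \emph{check value} of party $u$ for a reference is $\rho^u$ if the look-up fails. Otherwise it is the sum of $v\rho^c$ over all field elements $v$ that $u$ sent or received in the rounds of the record, where $c$ is the number of the corresponding triple.

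A proposal $p=(s,i,e)$ \emph{passes} if the sum of all check values equals $\sum_c e_c\rho^c$, where the entries of $e$ are numbered as belonging to round $\dep(p)$. The empty proposal always passes.

\subsection{The search}
Algorithm~\ref{alg:step} describes one step. Each step creates exactly $L$ proposals. Within an epoch, we pretend that all steps before its first one created only empty proposals. Malformed data is replaced by a default.

\begin{algorithm}[t]
\caption{Step $s$ of the search}
\label{alg:step}
\small
\begin{enumerate}
\item \textbf{Query.} The \emph{active} proposals are the empty one and the $LM$ proposals of the last $M$ steps. They get indices $0,\dots,LM$. For each scale $k=2,4,\dots,2^{\lceil\log S\rceil}$, the leader draws $R$ \emph{probed} proposals, independently and uniformly from those of the last $Mk$ steps. It then draws a seed. The query $a_s$ contains the seed, references to all active and probed proposals, and the syndromes of the corrections of the active ones.

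\item \textbf{Out-sweep.} Coordinate $j$ of $\Enc(a_s)$ is forwarded down out-tree $j$. Each party list decodes what it receives.

\item \textbf{Extension.} For each query $a$ in its list and each index $i$, a party looks up the record, applies the correction, and computes its messages for the next round of $\Pi$. For the empty proposal it starts from the empty view. If the look-up fails, it uses zero messages.

\item \textbf{Direct exchange.} Each party picks a coordinate $j$ in which the codewords of its list are pairwise different. On each outgoing link it sends a packet. The packet contains $j$ and, for each $a$ in its list, the tag $\Enc(a)_j$ and the messages for all indices. It is encoded by a Reed--Solomon code of length $r\kappa$ and dimension $r\kappa/2$.

For each $a$ in its own list, the receiver takes the messages tagged $\Enc(a)_j$, or zeros if there are none. For each $i$ whose look-up succeeded, it appends the messages it received to the corrected record, and files the result under $(s,a,i)$.

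\item \textbf{Response.} A party's response to $a$ contains its check values for all active and probed proposals. For each index $i$, it also contains the syndrome of the vector in $\F^{m\kappa}$ that holds the messages the party has just sent and received, and is zero on all other links.

\item \textbf{In-sweep.} Identify $\F^K$ with an extension field of $\F$. Each party interpolates a polynomial of degree less than $L$ that maps every query in its list to the response. It encodes the coefficients with $\Enc$. Coordinate $j$ of these codewords is summed up in-tree $j$. The leader list decodes the sum and evaluates each resulting polynomial at $a_s$. This gives at most $L$ \emph{answers}.

\item \textbf{New proposals.} For each answer, the leader collects
\begin{itemize}
\item every probed proposal that passes, and
\item $(s,i,e)$, for every index $i$ whose active proposal passes and whose summed syndrome decodes to a vector $e$.
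\end{itemize}
It keeps the deepest of these, or the empty proposal if there is none. Empty proposals are added to make the total $L$.
\end{enumerate}
\end{algorithm}

The coordinate $j$ in the direct exchange exists. Indeed, there are fewer than $L^2/2$ pairs of codewords in a list, and each pair agrees in fewer than $\delta^2B/4$ coordinates. A packet has $O(L^2M\kappa)$ field elements, so it fits in its code when $r$ is large.

\subsection{The selection}
In each epoch, the parties simulate the following three-round protocol on the star. Its inputs are the records and proposals of earlier epochs.
\begin{enumerate}
\item The hub draws $Q=C'\log T$ proposals, independently and uniformly from those of earlier epochs, where $C'=C'(\delta)$ is large. It draws a seed, and sends all leaves the seed and references to these proposals.
\item Each leaf returns its check values.
\item The hub sends all leaves a \emph{verdict}. This is the seed and a reference to a drawn proposal that passes and has depth greater than $T$. If there is none, the verdict is $\bot$.
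\end{enumerate}
The hub's coins are tossed once, at the start of the epoch. In the first epoch the verdict is $\bot$. After round three, there is only one possible message on each link.

To simulate this protocol, split the $2S$ sweeps of the epoch into $4/\delta$ frames of $F=2T$ sweeps. The receivers hold estimates as in Section~\ref{sec:potential}. In each frame, every sender transmits its entire target by Lemma~\ref{lem:frame}, with a Reed--Solomon code. Each receiver moves its estimate toward the guessed point, by a distance equal to its confidence.

A target is described by three messages and a depth that is a multiple of $1/(BF)$. So all targets together take $O(nQ)$ field elements. The code can have dimension $\Omega(\delta BT)$, which is enough because $B\ge\log T$ and $T\ge C_0n$.

At the end of the epoch, let $\ell$ be the depth of a leaf's estimate. If $\ell>3$, the party reads the verdict from the third message and looks it up. It then casts a \emph{vote} of weight $(\ell-3)\delta/4$ for the first $T$ rounds of the retrieved record. It abstains if $\ell\le3$, if the verdict is $\bot$, or if it retrieves no record of at least $T$ rounds.

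After the last epoch, each party outputs the view for which it cast the greatest total weight.

\section{The efficient coding scheme: Analysis}\label{sec:analysis}
We prove the following formal version of Theorem~\ref{thm:main2}.

\begin{theorem}\label{thm:eff}
Let $T\ge n$. The scheme of Section~\ref{sec:eff} runs in polynomial time, given the next-message function of $\Pi$. It communicates $O_\delta(T(mb+m\log T+n\log^2T))$ bits. Against any adversary that makes at most $(1-6\delta)N/(2h)$ errors, it succeeds with probability at least $1-1/T$.
\end{theorem}

We first show that the tests are accurate. We then show that the search succeeds in any epoch with few errors, and finally we count the votes.

\subsection{Bounding hash collisions}
\begin{lemma}\label{lem:hash}
Except with probability $T^{-2}$, the following holds for every seed drawn by the leader and every proposal $p=(s,i,e)$ referenced with it.
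\begin{enumerate}
\item A party that looks up this reference retrieves its record $(s,a_s,i)$ if it holds $(s,i)$, and fails otherwise.
\item With the resulting check values, $p$ passes if and only if it is valid.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a seed, and assume that the claim holds for all earlier ones. By induction on the steps, all records $(s,a_s,i)$ then have exactly $\dep(p)$ rounds. The lists of step $s$, these records and $p$ are fixed before the seed is drawn.

Two distinct queries have the same fingerprint with probability at most $K/|\F|$. If no query in a list for step $s$ collides with $a_s$, the first part holds.

For the second part, subtract $\sum_ce_c\rho^c$ from the sum of the check values, and view the result as a polynomial in $\rho$. If party $u$ does not hold $(s,i)$, the monomial $\rho^u$ appears in it. If all parties hold $(s,i)$, its coefficients are the differences between the elements sent and those received, after $e$ is applied. All these differences vanish exactly when every view is true, by induction on the rounds of $\Pi$. So the polynomial is zero if and only if $p$ is valid. A nonzero one vanishes at the seed with probability at most its degree divided by $|\F|$.

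The degrees, and the numbers of seeds, references and list entries, are bounded by a fixed polynomial in $bT$. A union bound completes the proof.
\end{proof}

From here on we assume that the conclusion of Lemma~\ref{lem:hash} holds.

\subsection{Progress of the search}
Call a step \emph{good} if it has fewer than $(1-\delta)B$ errors.

\begin{lemma}\label{lem:good}
A good step creates a valid proposal $p$ with the following properties. For every valid active proposal $p'$, we have $\dep(p)\ge\dep(p')+1$. For every valid probed proposal $p'$, we have $\dep(p)\ge\dep(p')$.
\end{lemma}
\begin{proof}
The out-trees are disjoint, so one error changes at most one coordinate of the word received by any party. Hence $a_s$ is in every list. In the same way, the sum of the parties' polynomials is in the leader's list. So one of the answers is the sum of the responses to $a_s$. Let $p$ be the proposal kept for this answer. By Lemma~\ref{lem:hash}, the proposals that pass in this answer are exactly the valid ones.

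Suppose that the active proposal with index $i$ is valid. Then every party computes its true messages for the next round, and files a record under $(s,a_s,i)$. Spoiling a packet takes more than $r\kappa/4$ errors, so fewer than $4B/(r\kappa)$ packets are spoiled. On every other link the true message is received, because the sender's tags are distinct.

Let $e$ be the difference between the messages sent and those received. It has at most $\lambda$ nonzero entries. By linearity, the parties' syndromes sum to the syndrome of $e$. The leader therefore recovers $e$, and $(s,i,e)$ is a valid proposal that is deeper by one.

Thus the leader collects only valid proposals. They include an extension of every valid active proposal, and every valid probed proposal. It keeps the deepest.
\end{proof}

\begin{lemma}\label{lem:search}
Except with probability $e^{-T/6}$ for each epoch, the following holds. If the epoch has at most $(1-2\delta)BS$ errors, then at least $T$ of its steps create a valid proposal of depth greater than $T$.
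\end{lemma}
\begin{proof}
Number the steps of the epoch $1,\dots,S$. We define \emph{productive} steps $t_1<t_2<\cdots$ inductively. Each is a good step, and $p_j$ denotes the proposal that Lemma~\ref{lem:good} provides in step $t_j$. Let $t_0=0$, and let $p_0$ be the empty proposal.

Consider a step $s$, and suppose that $t_1,\dots,t_{j-1}$ are the productive steps before it. Let $k\ge1$ be the least power of two such that
\[
k\ge j\qquad\text{or}\qquad s-t_{j-k}\le Mk.
\]
Call the step \emph{unlucky} if $1<k<j$ and none of $p_{j-k},\dots,p_{j-1}$ is probed. The step is productive if it is good and not unlucky.

The value of $k$ is determined before step $s$ begins. If $1<k<j$, then $p_{j-k},\dots,p_{j-1}$ are $k$ of the $LMk$ proposals of the last $Mk$ steps. So, conditioned on any past, the step is unlucky with probability at most
\[
\big(1-1/(LM)\big)^R\le\delta/8.
\]
Recall that $\delta S=4T$. By the Chernoff bound, at most $T$ steps are unlucky, except with probability $e^{-T/6}$.

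At most $(1-2\delta)S/(1-\delta)\le(1-\delta)S$ steps fail to be good. So at least $4T$ steps are good, and the number of productive steps is some $J\ge3T$.

For each $j\ge1$ we now choose a \emph{jump} from $j$ to a smaller index $j'$, using the value of $k$ at step $t_j$.

If $k=1$, then $p_{j-1}$ is active. We take $j'=j-1$ and call the jump \emph{short}. By Lemma~\ref{lem:good}, $\dep(p_j)\ge\dep(p_{j'})+1$.

If $k>1$, we call the jump \emph{long}. When $k\ge j$ we take $j'=0$. When $k<j$ we take $j'\ge j-k$ such that $p_{j'}$ is probed. In both cases $\dep(p_j)\ge\dep(p_{j'})$ and $j-j'\le k$. Let $k'$ be the largest power of two with $k'<k$ and $k'\le j-j'$. Then $k'\ge(j-j')/2$. By the minimality of $k$,
\[
t_j-t_{j'}\ge t_j-t_{j-k'}>Mk'\ge M(j-j')/2.
\]

Follow the jumps from $J$ down to $0$. Their lengths $j-j'$ sum to $J$, and their time intervals do not overlap. So the long jumps have total length at most $2S/M=T$, and there are at least $2T$ short jumps. Read upward from $0$, the depth never decreases along this chain, and it increases at each short jump. Hence at least $T$ proposals on the chain have depth greater than $T$.
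\end{proof}

\subsection{Reliability of the votes}
Let $\mu_\nu$ be the number of errors in epoch $\nu$, divided by $2BS$. Fix a party, and consider its estimate at the end of the epoch. If the estimate has depth $\ell>3$, its \emph{signed weight} is $(\ell-3)\delta/4$ when its verdict is that of the noiseless selection protocol, and the negative of this otherwise. If $\ell\le3$, the signed weight is $0$.

\begin{lemma}\label{lem:vote}
The signed weight in epoch $\nu$ is at least $1-3\delta-2\mu_\nu$.
\end{lemma}
\begin{proof}
Let $\theta$ be the minimum of $P$ over all estimates on the star. Consider a frame in which all links have reliability at least $g$. By Lemma~\ref{lem:potential}, every target has $P\ge\theta+1$. A receiver that guesses its target correctly has confidence $\gamma\ge g$, and its new estimate has $P\ge\theta+\gamma$. A receiver that guesses wrongly has $-\gamma\ge g$, and its new estimate has $P\ge\theta-\gamma$. So the minimum increases by at least $g$.

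We sum the bound of Lemma~\ref{lem:frame} over the $2S/F=4/\delta$ frames. Every final estimate has
\[
P\ge(4/\delta)(1-2\delta-2\mu_\nu).
\]
If $\ell\le3$ or the verdict is right, then $\max\{\ell-3,0\}\ge P-3$. If $\ell>3$ and the verdict is wrong, the estimate leaves the true path at depth at most $2$. Then $P\le4-\ell$, so $3-\ell\ge P-1$. In each case the signed weight is at least $(P-3)\delta/4$.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:eff}}
By~\eqref{eq:params} and $h\ge n$, a step has at most
\[
2(Bh+m)+mr\kappa\le2(1+\delta)Bh
\]
slots. There are $S/\delta$ steps, so $N=O_\delta(T(m\kappa+n\log T))$. Each symbol has $O_\delta(\log(bT))$ bits. As $m\ge n$ and $\log^2b=O(b)$, this gives the stated communication. Each party keeps $O_\delta(T)$ records of $O_\delta(T)$ rounds, and all codes used are Reed--Solomon codes. So the scheme runs in polynomial time.

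The adversary makes at most $(1-6\delta)N/(2h)$ errors. Hence the average $\bar\mu$ of the numbers $\mu_\nu$ satisfies
\begin{equation}\label{eq:budget}
\bar\mu\le(1-6\delta)(1+\delta)/2<1/2-2\delta.
\end{equation}
Let $\nu^*$ be the first epoch with $\mu_{\nu^*}\le1/2-\delta$. It exists by~\eqref{eq:budget}, and it has at most $(1-2\delta)BS$ errors. By Lemma~\ref{lem:search}, it creates at least $T$ valid proposals of depth greater than $T$.

There are only $LS/\delta=8T/\delta^3$ proposals in all. So in each later epoch the hub draws one of these valid proposals, except with probability $(1-\delta^3/8)^Q\le T^{-2}$. Together with Lemmas~\ref{lem:hash} and~\ref{lem:search}, the total probability of the exceptional events is at most $1/T$, since $T\ge C_0$. Assume that none of them occurs.

In every epoch, the noiseless verdict is then either $\bot$ or a reference to a valid proposal of depth greater than $T$. In epochs after $\nu^*$ it is the latter. A correction affects only the last round of a record, so such a reference gives each party its true view of the first $T$ rounds.

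Fix a party. Let $w_\nu$ be the weight of its vote in epoch $\nu$, taken positively if the vote is for its true view and negatively otherwise. Let $w_\nu=0$ if it abstains. Write $g_\nu=1-3\delta-2\mu_\nu$. A right verdict never produces a vote for a wrong view, so Lemma~\ref{lem:vote} gives $w_\nu\ge\min\{0,g_\nu\}$. There are three cases.
\begin{itemize}
\item If $\nu<\nu^*$, then $\mu_\nu>1/2-\delta$. So $g_\nu<0$, and $w_\nu\ge g_\nu$.
\item If $\nu=\nu^*$, then $w_\nu\ge g_\nu-1$, because $g_\nu\le1$.
\item If $\nu>\nu^*$, a right verdict produces a vote for the true view. So $w_\nu$ is at least the signed weight, and $w_\nu\ge g_\nu$.
\end{itemize}
Summing over the $1/\delta$ epochs and using~\eqref{eq:budget},
\[
\sum_\nu w_\nu\ge\frac{1-3\delta-2\bar\mu}{\delta}-1=\frac{1-4\delta-2\bar\mu}{\delta}>0.
\]
The true view therefore receives more weight than all other views together, and every party outputs it. \hfill$\blacksquare$

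\end{document}
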